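\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SDP}{SDP}
\DeclareMathOperator{\dist}{dist}
\newcommand{\SoS}{\mathrm{SoS}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\D}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\Ind}{\mathbb I}
\newcommand{\eps}{\varepsilon}
\newcommand{\Noise}{\mathrm N}

\title{Near-Optimal Semidefinite Extended Formulation\\ Lower Bounds for Refuting Random CSPs}
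\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Refuting a random constraint satisfaction problem (CSP) is believed to be hard over a wide range of densities. We show that no semidefinite program with a fixed feasible region does much better at this task than the sum-of-squares hierarchy.

Let $P$ be a $k$-ary predicate that supports a $(t-1)$-wise uniform distribution on its satisfying assignments. Consider random instances with $\Delta n$ constraints, and put $\ell=n/\Delta^{2/(t-2)}$. We prove that a semidefinite extended formulation that refutes such instances with constant probability has size $\exp(\Omega(\ell/\log^2\ell))$. For the largest admissible $t$, this is optimal up to a polylogarithmic factor in the exponent. The previous bound, due to Brown-Cohen and Raghavendra, was $\exp(\ell^{(1-\nu)(t-2)/k})$ for every $\nu>0$, and it applied only to linear programs. For random $3$-SAT with linearly many clauses, the exponent rises from about $n^{1/3}$ to $n/\log^2n$.

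In two settings we remove the logarithms. Certifying a nearly correct value for random instances of large constant density requires size $2^{\Omega(n)}$. So does beating the random assignment on worst-case instances, which improves the recent bound $\exp(\Omega(n/\log^2 n))$ of Kothari and Lin.
\end{abstract}

\section{Introduction}

Random constraint satisfaction problems are easy to generate and, at many densities, seem very hard to solve. Since the work of Feige \cite{Fei02}, their presumed hardness has been a basis for results in approximation, learning and cryptography. Unconditional evidence is available only for restricted algorithms. This paper treats the class of all semidefinite programming (SDP) relaxations whose feasible region is chosen before the instance is seen.

\paragraph{Refuting random CSPs.}
An instance $I$ of $\mathrm{CSP}(P)$ consists of $m$ constraints on $n$ Boolean variables, each applying the predicate $P$ to $k$ literals. Suppose that about $\Delta n$ constraints are drawn at random. With high probability, no assignment satisfies more than an $\E P+O(\Delta^{-1/2})$ fraction of them, where $\E P$ is the fraction of inputs that $P$ accepts. The task is to certify a bound of this kind.

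\begin{definition}[Refutation]
A relaxation \emph{$\eps$-refutes} random instances if its value is at most $(1-\eps)m$ with probability bounded away from zero.
\end{definition}

\paragraph{The sum-of-squares hierarchy.}
The power of sum-of-squares (SoS) on this problem is well understood. Let $t\ge3$, and suppose that the satisfying assignments of $P$ support a $(t-1)$-wise uniform distribution but no $t$-wise uniform one. Up to logarithmic factors, the SoS degree needed for refutation is then
\[
\ell:=\frac{n}{\Delta^{2/(t-2)}}.
\]
The upper bound is due to \cite{AOW15,RRS17} and the lower bound to \cite{KMOW17}.

\paragraph{Extended formulations.}
Yannakakis \cite{Yan91} introduced a model in which the feasible region may be any polyhedron that depends only on $n$. Allowing a spectrahedron gives SDP extended formulations, which include the SoS hierarchy. For random instances, Brown-Cohen and Raghavendra \cite{BR19} proved that a \emph{linear} program which $\eps$-refutes, for a constant $\eps>0$, has size at least
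\begin{equation}\label{eq:old}
\exp\Big(\big(n^{t-2}/\Delta^2\big)^{(1-\nu)/k}\Big)=\exp\big(\ell^{(1-\nu)(t-2)/k}\big)\qquad\text{for every }\nu>0.
\end{equation}
For \emph{worst-case} instances, Kothari and Lin \cite{KL26} recently proved an SDP lower bound of $\exp(\Omega(n/\log^2n))$.

\paragraph{Is sum-of-squares optimal on random instances?}
These results leave open whether some other SDP, or even some LP, refutes random instances with size $\exp(\ell^{1-\Omega(1)})$. We show that none does.

\subsection{Our Results}

Throughout, $3\le t\le k$ are fixed and $1\le\Delta\le(n/\log n)^{(t-2)/2}$, so that $\log n\le\ell\le n$. Random instances are drawn from the distribution of \cite{BR19}, recalled in Section~\ref{sec:prelim}. We write $\SDP(I)$ for the value of a formulation on $I$. ``With high probability'' means with probability $1-o(1)$ as $n\to\infty$, uniformly over formulations.

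\begin{theorem}\label{thm:main}
There is $c=c(k)>0$ with the following property. Suppose that $P$ is satisfied with probability $\beta$ under some $(t-1)$-wise uniform distribution. Then every SDP formulation of size at most $\exp(c\ell/\log^2\ell)$ satisfies, with high probability,
\[
\SDP(I)\ge(\beta-o(1))\,m .
\]
If $\beta=1$, then with high probability $\SDP(I)\ge\big(1-\exp(-c\ell/\log^2\ell)\big)m$.
\end{theorem}

For $k$-SAT and $k$-XOR we may take $t=k$ and $\beta=1$, which gives the following.

\begin{corollary}
Let $\eps>0$ be constant. An LP or SDP formulation that $\eps$-refutes random $k$-SAT or $k$-XOR has size $\exp(\Omega(\ell/\log^2\ell))$, where $\ell=n/\Delta^{2/(k-2)}$. If $\Delta\le n^{(k-2)/2-\Omega(1)}$, this holds even for $\eps=1/m$, that is, for certifying that one constraint must be violated.
\end{corollary}

Since $(t-2)/k<1$, Theorem~\ref{thm:main} improves \eqref{eq:old} by a power in the exponent for every predicate and every density covered there. For example, for $3$-SAT with $n^{1.4}$ clauses the exponent rises from about $n^{1/15}$ to $n^{1/5}/\log^2n$.

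The theorem is nearly tight in both size and value. For $\Delta\to\infty$, SoS of degree $\ell\cdot\mathrm{polylog}\,n$ certifies the bound $(\beta'+o(1))m$, where $\beta'$ is the largest probability that $P$ is satisfied under a $t$-wise uniform distribution \cite{AOW15,RRS17}; see \cite[Theorem~1.4]{KMOW17}. This SDP has size $\exp(\ell\cdot\mathrm{polylog}\,n)$.

\paragraph{Lower bounds without logarithmic losses.}
If the formulation must come close to the true optimum, we can remove the factor $\log^2\ell$.

\begin{theorem}\label{thm:sharp}
There is $c=c(k)>0$ with the following property. Let $P\not\equiv1$ support a $(t-1)$-wise uniform distribution on its satisfying assignments. Then every SDP formulation of size at most $\exp(c\ell)$ satisfies, with high probability,
\[
\SDP(I)\ge\Big(\E P+\frac{c}{\log(2\Delta)}\Big)m .
\]
\end{theorem}

For a large constant $\Delta$, this value exceeds the true optimum by a constant fraction of $m$, and the size bound is $2^{\Omega(n)}$. That is optimal, because an LP of size $2^n$ is exact. The same tool settles the worst case.

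\begin{theorem}\label{thm:worst}
Let $P$ support a pairwise uniform distribution on its satisfying assignments, and let $\eps>0$. There is $c=c(P,\eps)>0$ such that, for large $n$, every SDP formulation of size at most $2^{cn}$ has an instance $I$ with optimum at most $(\E P+\eps)m$ and $\SDP(I)\ge(1-2^{-cn})m$.
\end{theorem}

This strengthens \cite[Theorem~1.1]{KL26}, where the size is $\exp(cn/\log^2n)$ and the SDP value is $(1-\eps)m$.

Two questions remain. We do not know whether the factor $\log^2\ell$ can be removed from Theorem~\ref{thm:main} itself. We also do not exclude a small formulation whose value is below $m$ by an exponentially small amount.

\paragraph{Pseudocalibration.}
The lifting theorems of \cite{CLRS13,KMR17,LRS15,KL26} place a hard instance on a small subset of the variables and average over the rest. As \cite{BR19} point out, this does not give a uniformly random instance. Like them, we work instead with the pseudocalibrated planted density. We show that, in every small formulation, the point defined by this density is almost feasible. The proofs of Theorems~\ref{thm:main} and~\ref{thm:sharp} use no SoS lower bound.

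\subsection{Related Work}

SoS lower bounds for random $k$-XOR and $k$-SAT are due to Grigoriev \cite{Gri01} and Schoenebeck \cite{Sch08}. They were extended to general predicates in \cite{BCK15,KMOW17}. See \cite{SH26} for recent sharp algorithms for $k$-XOR. A consequence for polynomial-size SDPs is stated in \cite[Corollary~1.5]{KMOW17}; it goes through \cite{LRS15}, and hence through padded instances.

Superpolynomial lower bounds for general LP formulations were first proved in \cite{FMP12}. For approximating CSPs they were proved in \cite{CLRS13,KMR17}, and for SDPs in \cite{LRS15}. The idea of approximating a positive semidefinite factor by low-degree squares comes from \cite{LRS15}.

The work closest to ours in technique is that of Kothari and Lin \cite{KL26}. They decompose a noisy positive semidefinite function of the \emph{assignment} into squares with small Fourier moments. Our Proposition~\ref{prop:thin} uses the same recursion as their Lemmas~3.3 and~3.7, with square roots, restarts and thresholds of order $i^22^i$, and the credit for this scheme is theirs. We apply it to functions of the \emph{instance}, and we control the remainders in $L^2$ rather than in the supremum norm. We also replace noise by deletion of constraints, which keeps every planted constraint satisfied.

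Lemma~\ref{lem:restrict}, which removes the logarithms, has a different proof. It is an induction on coordinates in a Schatten norm, in the style of matrix hypercontractivity \cite{BRW08}. A recent preprint \cite{Ope26} proves an exponential SDP lower bound for the matching polytope. We have not compared its proof with ours and do not exclude an overlap with that lemma.

Pseudocalibration was introduced in \cite{BHK16}. The use of subsampling to relate SDPs to low-degree matrix polynomials appears in \cite{HKP17}. Lemma~\ref{lem:lowdeg} is a low-degree estimate of a familiar kind; compare \cite{FPV15,BR19}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
For matrices, $\langle A,B\rangle=\tr(A^\top B)$ and $|A|$ is the Frobenius norm. For a random matrix, $\|A\|_s=(\E|A|^s)^{1/s}$ and $\|A\|=\|A\|_2$. The negative part of a symmetric matrix $A$ is written $A_-$, so that $A_-\succeq0$ and $\langle A,A_-\rangle=-|A_-|^2$. We abbreviate positive semidefinite to PSD. The assignment $x$ is uniform in $\{\pm1\}^n$, and $f_I(x)$ is the number of constraints of $I$ that it satisfies. Implicit constants depend only on $k$, and $n$ is large.

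\subsection{Semidefinite Programming Formulations}

\begin{definition}
An \emph{SDP formulation of size $R$} consists of an affine space $\mathcal A$ of real symmetric $R\times R$ matrices, a PSD matrix $Y^x\in\mathcal A$ for each assignment $x$, and an affine function $\varphi_I$ for each instance $I$, such that $\varphi_I(Y^x)=f_I(x)$. Its value is
\[
\SDP(I)=\sup\{\varphi_I(Y):Y\in\mathcal A,\ Y\succeq0\}.
\]
\end{definition}

We use formulations only through the next lemma. Its first step is a rescaling in the spirit of \cite{BDP15}.

\begin{lemma}\label{lem:feasible}
For every formulation of size $R$ there are PSD matrices $Q(x)$, of size at most $R$ and with $\tr Q(x)\le R$, for which the following holds. Let $H\colon\{\pm1\}^n\to\mathbb R$ and $\delta\ge0$ satisfy $\E H\ge\frac12$ and $\E_x[H(x)Q(x)]\succeq-\delta\,\Id$. Then for every instance $I$ and every $\beta\in[0,1]$,
\[
\SDP(I)\ge\beta m-2\big|\E_x[H(x)(f_I(x)-\beta m)]\big|-2\delta m .
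\]
\end{lemma}
\begin{proof}
Restrict all matrices to the span of the ranges of the $Y^x$. Let $\Sigma$ maximize the determinant over the convex hull of the $Y^x$, and put $Q(x)=\Sigma^{-1/2}Y^x\Sigma^{-1/2}$. The derivative of $\log\det((1-s)\Sigma+sY^x)$ at $s=0$ is nonpositive, which gives $\tr Q(x)\le R$.

The matrix $Y=(\E_x[H(x)Y^x]+\delta\Sigma)/(\E H+\delta)$ is PSD and is an affine combination of the $Y^x$. It is therefore feasible. Moreover,
\[
\varphi_I(Y)-\beta m=\frac{\E_x[H(f_I-\beta m)]+\delta(\varphi_I(\Sigma)-\beta m)}{\E H+\delta},
\]
and $\varphi_I(\Sigma)\ge0$.
\end{proof}

The lemma also covers an LP with $R$ inequalities $Ay\le b$ and solution points $y^x$. Take $Y^x=\mathrm{diag}(b-Ay^x)$, and form the same affine combination of the $y^x$.

\subsection{Random Instances of Constraint Satisfaction Problems}

A \emph{scope} is an ordered $k$-tuple of distinct variables, and $E_{n,k}$ is the set of scopes. The constraint with scope $S$ and signs $b_S\in\{\pm1\}^k$ is $P(b_S\circ x_S)$, where $\circ$ is the entrywise product.

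\begin{definition}
An instance $I=(G,b)$ from $\D(p)$ is drawn as follows. Each scope belongs to $G$ independently with probability $p$, and each $S\in G$ receives independent uniform signs $b_S$. We write $m=|G|$ and fix $p=\Delta n/|E_{n,k}|$.
\end{definition}

In our range $p=o(1)$, and $m=(1+o(1))\Delta n$ with high probability. The \emph{$L$-thinning} of an instance keeps each constraint independently with probability $1/L$. It maps $\D(Lp)$ to $\D(p)$.

\subsection{Low-Degree Sums of Squares}

Fix a finite set $G$, and consider matrix-valued functions of a uniform $b\in(\{\pm1\}^k)^G$. The \emph{degree} of a Fourier character is the number of blocks $b_S$ that it involves. We write $B^{=j}$ for the degree-$j$ part of $B$. Let $\SoS_d$ be the set of functions $BB^\top$ where $B$ has degree at most $d$ and any number of columns. Distances are measured in the norm $\|\cdot\|$. We fix the constants
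\[
w=4\cdot9^k,\qquad L=16w^4 .
\]

\begin{lemma}\label{lem:truncate}
If $\|B\|^2\le M$ and $\|B^{=j}\|^2\le Mw^{-j}$ for all $j>d$, then $\dist(BB^\top,\SoS_d)\le3M2^{-d}$.
\end{lemma}
\begin{proof}
A real function $f$ of degree at most $j$ has degree at most $kj$ in the individual bits. Bonami's lemma \cite[Chapter~9]{OD14} therefore gives $\|f\|_4\le3^{kj/2}\|f\|_2$. The same bound holds for matrix-valued functions, because $\|\sum_if_i^2\|_2\le\sum_i\|f_i\|_4^2$.

Write $B=B_{\rm lo}+B_{\rm hi}$, where $B_{\rm lo}$ is the part of degree at most $d$. Then
\[
\|B_{\rm lo}\|_4\le3^{kd/2}\sqrt M,\qquad
\|B_{\rm hi}\|_4\le\sqrt M\sum_{j>d}(3^k/w)^{j/2}\le2^{-d}3^{-kd/2}\sqrt M .
\]
Hence $\|BB^\top-B_{\rm lo}B_{\rm lo}^\top\|\le2\|B_{\rm lo}\|_4\|B_{\rm hi}\|_4+\|B_{\rm hi}\|_4^2\le3M2^{-d}$.
\end{proof}

\section{Proof Overview}

Let $\mu_x(I)$ be the density of instances planted at $x$, and let $\bar\mu_x(I)$ be its truncation to degree $2d$. We apply Lemma~\ref{lem:feasible} with $H(x)=\bar\mu_x(I)$. When $d$ is a small multiple of $\ell$ or less, second moment estimates show that $H$ has mean close to one and has the planted objective value. The real task is to show that
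\[
F(I)=\E_x[\bar\mu_x(I)Q(x)]
\]
is almost PSD for most $I$. Equivalently, $\E\langle F,\Phi\rangle$ should be almost nonnegative for every PSD function $\Phi$ of the instance.

\paragraph{Squares in the instance.}
If $\Phi\in\SoS_d$, then $\Phi$ cannot distinguish $\bar\mu_x$ from the true density $\mu_x$, and so $\E\langle F,\Phi\rangle\ge0$. A general $\Phi$ is far from $\SoS_d$. However, $\bar\mu_x$ is consistent under thinning. We may therefore draw a denser instance $I'\sim\D(Lp)$ and replace $\Phi$ by its average over the thinnings of $I'$. This changes $\ell$ only by a constant factor.

\paragraph{Sum-of-squares decompositions.}
We show that this average is within about $2^{-T}$ of $\SoS_d$ for $d=O(T\log^2T)$. The thinning is performed in $2T$ small steps. We take the square root of $\Phi$ and expand it in the randomness of these steps. A component that involves this randomness in few coordinates has a rapidly decaying Fourier tail, and we keep it. The other components form a PSD remainder of smaller norm, on which we start again. Taking $T$ to be a multiple of $\log R$ proves Theorem~\ref{thm:main}.

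If we may instead rerandomize all but a small fraction of the coordinates, a second decomposition achieves $d=O(T)$. We apply it to the signs of the instance to get Theorem~\ref{thm:sharp}, and to the assignment to get Theorem~\ref{thm:worst}.

\paragraph{Outline of the rest of the paper.}
Section~\ref{sec:pc} defines $F$ and records its algebraic properties. Section~\ref{sec:csp} proves the second moment estimates. Section~\ref{sec:decomp} gives the two decompositions, and Section~\ref{sec:proofs} proves the theorems.

\section{Pseudo-Calibration}\label{sec:pc}

Let $\eta$ be the density of a $(t-1)$-wise uniform distribution on $\{\pm1\}^k$. Thus $0\le\eta\le2^k$, $\E\eta=1$, and $\hat\eta(U)=0$ for $0<|U|<t$. Put $\beta=\E[\eta P]$. Fix a formulation of size $R$, with matrices $Q(x)$ as in Lemma~\ref{lem:feasible}.

\begin{definition}
For an instance $I=(G,b)$, let $g_{x,S}(I)=\eta(b_S\circ x_S)-1$ if $S\in G$, and let $g_{x,S}(I)=0$ otherwise. For $J\subseteq E_{n,k}$, put $g_{x,J}=\prod_{S\in J}g_{x,S}$. Define
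\[
\mu_x=\prod_S(1+g_{x,S})=\sum_Jg_{x,J},\qquad
\bar\mu_x=\sum_{|J|\le2d}g_{x,J},\qquad
F(I)=\E_x[\bar\mu_x(I)Q(x)].
\]
\end{definition}

These formulas do not involve $p$. For fixed $G$, let $\Noise_\rho$ be the noise operator that keeps each block $b_S$ with probability $\rho$ and otherwise resamples it. It multiplies the degree-$j$ part of a function by $\rho^j$.

\begin{lemma}\label{lem:algebra}
The function $F$ has the following properties.
\begin{enumerate}
\item Fix $G$. Every matrix-valued function $\Psi$ of $b$ satisfies $\E_b\langle F,\Psi\rangle\ge-\|F\|\dist(\Psi,\SoS_d)$, where the norm and the distance are taken over $b$.
\item If $I'\sim\D(Lp)$ and $I$ is its $L$-thinning, then $\E[F(I')\mid I]=F(I)$.
\item Replacing $\eta$ by $1+\rho(\eta-1)$ replaces $F$ by $\Noise_\rho F$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $J\subseteq G$, the function $g_{x,J}$ is a combination of characters that involve exactly the blocks in $J$. This gives the third statement. It also shows that $\bar\mu_x$ is the projection of $\mu_x\ge0$ to degree at most $2d$. So for $\Psi_0\in\SoS_d$,
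\[
\E_b\langle F,\Psi_0\rangle=\E_x\E_b\big[\mu_x\langle Q(x),\Psi_0\rangle\big]\ge0 .
\]
The first statement follows by Cauchy--Schwarz.

For the second, condition on $I$ and on the scopes of $I'$. The signs of the deleted constraints are still independent and uniform. Hence $g_{x,J}(I')$ has conditional mean zero unless all scopes of $J$ are in $I$, in which case it equals $g_{x,J}(I)$.
\end{proof}

\section{Pseudo-Calibration for CSPs}\label{sec:csp}

\subsection{The Low-Degree Part of the Planted Density}

\begin{lemma}\label{lem:lowdeg}
There is $C_0=C_0(k)\ge1$ such that the following holds for $I\sim\D(p')$ with $p'\le Lp$. For every function $h$ from $\{\pm1\}^n$ to a Euclidean space and every $0\le j\le\ell$,
\[
\sum_{|J|=j}\E_I\big|\E_x[h(x)g_{x,J}]\big|^2\le\Lambda_j\,\E_x|h(x)|^2,
\qquad\text{where }\Lambda_j=\big(C_0\sqrt{j/\ell}\big)^j\text{ and }\Lambda_0=1 .
\]
\end{lemma}
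\begin{proof}
Let $j\ge1$. For assignments $x,x'$ and $z=x\circ x'$, we have $\E_I[g_{x,S}\,g_{x',S}]=K_S(z)$, where
\[
K_S(z)=p'\sum_{|U|\ge t}\hat\eta(U)^2\prod_{i\in U}z_{S_i}.
\]
Put $e_j=\sum_{|J|=j}\prod_{S\in J}K_S$. By independence of the scopes, the sum to be bounded equals
\[
\E_{x,x'}\big[\langle h(x),h(x')\rangle\,e_j(x\circ x')\big]=\sum_{\alpha\subseteq[n]}\hat e_j(\alpha)\,|\hat h(\alpha)|^2 .
\]
It therefore suffices to show that $\hat e_j(\alpha)\le\Lambda_j$ for every $\alpha$.

Define $K_S$ by the same formula for all $S\in[n]^k$, and let $K$ be the sum of all these functions. Each $K_S$ is a nonnegative combination of characters, so
\[
\hat e_j(\alpha)\le\widehat{K^j}(\alpha)/j!\le\E|K|^j/j!\,.
\]
With $\bar z=\frac1n\sum_iz_i$, we have
\[
|K(z)|=p'n^k\Big|\sum_{|U|\ge t}\hat\eta(U)^2\bar z^{|U|}\Big|\le2^{k+1}L\Delta n\,|\bar z|^t,
\]
because $\E\eta^2\le2^k$ and $pn^k\le2\Delta n$. Khintchine's inequality gives $\E|\bar z|^{tj}\le(tj/n)^{tj/2}$, and $j!\ge(j/e)^j$. Hence
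\[
\hat e_j(\alpha)\le\big(C_0\,\Delta\,(j/n)^{(t-2)/2}\big)^j=\big(C_0\,(j/\ell)^{(t-2)/2}\big)^j\le\Lambda_j,
\]
with $C_0=2^{k+1}eLk^{k/2}$.
\end{proof}

Put $c_1=1/(32C_0^2)$, and assume from now on that $d\le c_1\ell$. Then $\Lambda_j\le4^{-j}$ for $j\le2d$. The terms $\E_x[h(x)g_{x,J}]$ for distinct $J$ are orthogonal in $I$, and $|Q(x)|\le R$. So under both $\D(p)$ and $\D(Lp)$,
\begin{equation}\label{eq:normF}
\|F\|\le2R .
\end{equation}

\subsection{The Objective Value}

\begin{proposition}\label{prop:value}
Let $I\sim\D(p)$, with $d\le c_1\ell$ and $d\to\infty$. Suppose that $\|F_-\,\Ind(m\le2\Delta n)\|\le\delta^2$ for some $\delta=o(1)$. Then with high probability
\[
\SDP(I)\ge\big(\beta-2\delta-4\cdot2^{-d}-4n^{-1/4}\,\Ind(\beta<1)\big)\,m .
\]
\end{proposition}
\begin{proof}
With high probability $\Delta n/2\le m\le2\Delta n$. By Markov's inequality, we also have $F(I)\succeq-\delta\,\Id$ with high probability.

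The variable $Z=\E_x\bar\mu_x$ has mean one. By Lemma~\ref{lem:lowdeg} with $h=1$, its variance is at most
\[
\sum_{j=1}^{2d}\Lambda_j\le\sum_{j\ge1}C_0\sqrt{j/\ell}\;4^{1-j}=O(\ell^{-1/2}).
\]
So $Z\ge\frac12$ with high probability.

Next let $u_{x,S}=\Ind(S\in G)\,(P(b_S\circ x_S)-\beta)$, so that $f_I(x)-\beta m=\sum_Su_{x,S}$. Let $u^*_{x,S}=u_{x,S}(1+g_{x,S})$. Splitting $\bar\mu_x$ according to whether $S\in J$ gives $\E_x[\bar\mu_x(f_I-\beta m)]=X_1+X_2$, where
\[
X_1=\sum_S\sum_{\substack{J\not\ni S\\|J|<2d}}\E_x[u^*_{x,S}\,g_{x,J}],\qquad
X_2=\sum_S\sum_{\substack{J\not\ni S\\|J|=2d}}\E_x[u_{x,S}\,g_{x,J}].
\]

To bound $X_2$, fix $S$ and condition on $S\in G$ and on $b_S$. Then $u_{x,S}$ is a function of $x$ bounded by one. By orthogonality and Lemma~\ref{lem:lowdeg}, the inner sum has conditional second moment at most $\Lambda_{2d}$. Thus $\E|X_2|\le\Delta n\,4^{-d}$, and $|X_2|\le2^{-d}\Delta n$ with high probability.

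If $\beta=1$, then $\eta\cdot(P-1)=0$ identically, so $X_1=0$. In general $|u^*_{x,S}|\le2^k$, and $u^*_{x,S}$ has mean zero over $b_S$. The terms of $X_1$ with different sets $J\cup\{S\}$ are therefore orthogonal. A set of size $j+1$ arises from $j+1$ terms. Cauchy--Schwarz and the same conditioning give
\[
\E X_1^2\le\sum_{j<2d}(j+1)\,\Delta n\,4^k\Lambda_j=O(\Delta n).
\]
So $|X_1|\le n^{-1/4}\Delta n$ with high probability. Now apply Lemma~\ref{lem:feasible} with $H(x)=\bar\mu_x(I)$.
\end{proof}

\section{Sum-of-Squares Decompositions}\label{sec:decomp}

The results of this section concern arbitrary PSD functions with values in the $R\times R$ matrices. They involve neither the predicate nor the formulation.

\subsection{Decomposing after Thinning}

\begin{proposition}\label{prop:thin}
Let $T=2^h$ with $h\ge1$, and let $d\ge18h^2T$. Fix $G$, let $b$ be uniform, and let $I$ be the $L$-thinning of $(G,b)$. Then every PSD function $\Phi$ of $I$ satisfies
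\[
\dist\big(\E[\Phi(I)\mid b],\,\SoS_d\big)\le8\sqrt R\;2^{-T}\,\|\Phi(I)\| .
\]
\end{proposition}

\begin{proof}
We first set up the thinning as a process in time. Put $\lambda=L^{1/(2T)}$ and $\pi_s=\lambda^{s-2T}$. Give each $S\in G$ an independent arrival time $\xi_S\in\{0,\dots,2T\}$ with $\Pr[\xi_S\le s]=\pi_s$. Let $I_s$ consist of the constraints $(S,b_S)$ with $\xi_S\le s$. Then $I_{2T}=(G,b)$, and $I_0$ is its $L$-thinning.

Let $\cG_s$ be the $\sigma$-field generated by $b$ and the variables $\max(\xi_S,s)$. These $\sigma$-fields decrease with $s$. Given $\cG_s$, the law of $(I_0,\dots,I_s)$ depends only on $I_s$.

Let $E_{s,S}$ be the corresponding conditional expectation in the single coordinate $S$. It averages over $\xi_S$ on the event $\xi_S\le s$, and it does nothing when $\xi_S>s$. It commutes with multiplication by $\cG_{s'}$-measurable functions for every $s'\ge s$.

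Fix a starting time $a<T$. For $\tau\in\{1,\dots,T,\infty\}^G$, let $\Pi_\tau$ be the product over $S$ of the operators
\[
E_{a+\tau_S-1,S}-E_{a+\tau_S,S}\quad(\text{if }\tau_S\le T),\qquad E_{a+T,S}\quad(\text{if }\tau_S=\infty).
\]
The $\Pi_\tau$ are mutually orthogonal projections whose sum is $\E[\,\cdot\mid\cG_a]$. Let
\[
r_i(\tau)=|\{S:\tau_S\le2^i\}|\qquad(0\le i\le h).
\]
Say that $\tau$ \emph{stops at $i$} if $i$ is the least index with $r_i(\tau)>9i^22^i$. Let $\Pi_{a,i}$ be the sum of the $\Pi_\tau$ that stop at $i$. Let $\Pi_{a,\infty}$ be the sum of those that never stop.

Whether $\tau$ stops at $i$ is unaffected by changing one value above $2^i$ to another. Summing over these values, we see that $\Pi_{a,i}$ is a polynomial in the $E_{s,S}$ with $a\le s\le a+2^i$. In particular,
\begin{equation}\label{eq:commute}
\Pi_{a,i}\text{ commutes with multiplication by $\cG_{a+2^i}$-measurable matrices.}
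\end{equation}
All the projections commute with multiplication by functions of $b$, and with $B\mapsto B^{=j}$.

\begin{algorithm}
Initially $\Phi_0=\Phi(I_0)$, and $\Phi_s=0$ for $0<s<2T$. For $a=0,\dots,T-1$ in turn:
\begin{enumerate}
\item Put $C_a=\Phi_a^{1/2}$ and $B_a=\Pi_{a,\infty}C_a$.
\item For each $0\le i\le h$, add to $\Phi_{a+2^i}$ the remainder
\[
\Phi_{a,i}=\E\big[(\Pi_{a,i}C_a)(\Pi_{a,i}C_a)^\top\,\big|\,\cG_{a+2^i}\big].
\]
\end{enumerate}
\end{algorithm}

The analysis consists of three claims.

\begin{claim}\label{cl:identity}
Each $\Phi_s$ is a PSD function of $I_s$, and
\[
\E[\Phi_0\mid b]=\sum_{a<T}\E[B_aB_a^\top\mid b]+\sum_{s\ge T}\E[\Phi_s\mid b].
\]
\end{claim}
\begin{proof}
The operator $E_{s,S}$ maps a function of the $S$-coordinate of $I_a$ to a function of the $S$-coordinate of $I_s$. So if $C_a$ is a function of $I_a$, then $\Pi_{a,i}C_a$ is a function of $(I_a,\dots,I_{a+2^i})$. It follows that $\Phi_{a,i}$ is a function of $I_{a+2^i}$. The first assertion follows by induction.

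Let $\Pi\ne\Pi'$ be two of $\Pi_{a,0},\dots,\Pi_{a,h},\Pi_{a,\infty}$, and let $Y$ be a matrix function of $b$. Then
\[
\E\langle Y\,\Pi C_a,\Pi'C_a\rangle=\E\langle\Pi(YC_a),\Pi'C_a\rangle=0 .
\]
Hence $\E[(\Pi' C_a)(\Pi C_a)^\top\mid b]=0$. Expanding $\Phi_a=C_aC_a^\top$ gives
\[
\E[\Phi_a\mid b]=\E[B_aB_a^\top\mid b]+\sum_i\E[\Phi_{a,i}\mid b].
\]
Sum this over $a<T$, and cancel $\Phi_1,\dots,\Phi_{T-1}$ from both sides.
\end{proof}

\begin{claim}\label{cl:count}
Let $C$ be any complex matrix function of $I_a$. Then
\[
\|\Pi_{a,i}C\|\le8^{-2^i}\|C\|\quad(1\le i\le h),\qquad
\|(\Pi_{a,\infty}C)^{=j}\|^2\le w^{-j}\|C\|^2\quad(j>d).
\]
\end{claim}
\begin{proof}
The functions of one coordinate of $I_a$ have the orthonormal basis
\[
1,\qquad\phi_\emptyset=\frac{\Ind(\xi_S\le a)-\pi_a}{\sqrt{\pi_a(1-\pi_a)}},\qquad
\phi_U=\frac{\Ind(\xi_S\le a)}{\sqrt{\pi_a}}\prod_{i\in U}b_{S,i}\quad(\emptyset\ne U\subseteq[k]).
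\]
We have $E_{a+s,S}\,\Ind(\xi_S\le a)=\lambda^{-s}\,\Ind(\xi_S\le a+s)$. So the images of the basis functions under $E_{a+s,S}$ are still orthogonal. Their squared norms are, respectively,
\[
1,\qquad\frac{\lambda^{-s}-\pi_a}{1-\pi_a},\qquad\lambda^{-s}.
\]
For each basis function, regard this squared norm as $\Pr[\tau_S>s]$ for a random $\tau_S\in\{1,\dots,T,\infty\}$. In all three cases, $\Pr[\tau_S=s]$ is nonincreasing for $1\le s\le T$. For a nonconstant basis function, $\Pr[\tau_S=\infty]\le\lambda^{-T}=1/(4w^2)$.

Expand $C=\sum_u\hat C(u)\phi_u$ in the product basis. By the orthogonality just noted, for every set $\mathcal E$ of vectors $\tau$,
\[
\Big\|\sum_{\tau\in\mathcal E}\Pi_\tau C\Big\|^2=\sum_u|\hat C(u)|^2\,{\Pr}_u[\tau\in\mathcal E].
\]
Here, under $\Pr_u$, the $\tau_S$ are independent with the laws above. It remains to bound two probabilities.

Let $i\ge1$. Condition on the set of coordinates with $\tau_S\le2^i$, and let $N$ be its size. Each of these coordinates independently has $\tau_S\le2^{i-1}$ with probability at least $\frac12$. Stopping at $i$ requires $N>9i^22^i$ and
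\[
r_{i-1}\le9(i-1)^22^{i-1}\le\frac N2\Big(1-\frac1i\Big)^2\le\frac N2-\frac N{2i}.
\]
By Hoeffding's inequality, this has probability at most $\exp(-N/(2i^2))\le\exp(-4.5\cdot2^i)\le64^{-2^i}$. That proves the first bound.

Each $\phi_u$ that occurs in $C^{=j}$ has at least $j$ nonconstant factors. If $\tau$ never stops, then at most $9h^2T\le j/2$ of its coordinates are finite. So among $j$ chosen nonconstant factors, at least $j/2$ have $\tau_S=\infty$. This has probability at most $2^j(4w^2)^{-j/2}=w^{-j}$, which proves the second bound.
\end{proof}

\begin{claim}\label{cl:contract}
We have $\|\Phi_{a,0}\|\le\frac25\|\Phi_a\|$, and $\|\Phi_{a,i}\|\le8^{-2^i}\|\Phi_a\|$ for $1\le i\le h$.
\end{claim}
\begin{proof}
Stopping at $0$ means that some $\tau_S$ equals $1$. So $\Pi_{a,0}C_a=C_a-\E[C_a\mid\cG_{a+1}]$, and $\Phi_{a,0}$ is a conditional variance. It suffices to show, for a random PSD matrix $C$ and $V=\E C^2-(\E C)^2$, that
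\[
\tr V^2\le\tfrac4{27}\,\E\tr C^4 .
\]
Let $y$ be a unit eigenvector of $V$ with eigenvalue $\theta\ge0$. The numbers $m_j=\E\langle y,C^jy\rangle$ are the moments of a probability distribution on $[0,\infty)$. We have $\theta=m_2-|(\E C)y|^2\le m_2-m_1^2$. H\"older's inequality gives $m_2^3\le m_1^2m_4$. Therefore
\[
\theta\le\sqrt{m_4}\,\max_{s\ge0}(s-s^3)=\sqrt{4m_4/27}.
\]
Square this and sum over an orthonormal eigenbasis. Since $\sqrt{4/27}<\frac25$, the first bound follows.

Now let $i\ge1$, and write $\Pi=\Pi_{a,i}$ and $Y=\Phi_{a,i}$. For complex $\zeta$, define
\[
W(\zeta)=Y^\zeta\,\Pi\big(\Phi_a^{1-\zeta}\big),
\]
where powers of a PSD matrix are taken to be zero on its kernel. The probability space is finite, so $W$ is entire and is bounded on the strip $0\le\operatorname{Re}\zeta\le1$.

When $\operatorname{Re}\zeta=0$, the matrix $Y^\zeta$ is a contraction, and Claim~\ref{cl:count} gives $\|W(\zeta)\|\le8^{-2^i}\|\Phi_a\|$. When $\operatorname{Re}\zeta=1$, we have $W(\zeta)=\Pi(Y^\zeta\Phi_a^{1-\zeta})$ by \eqref{eq:commute}. Here $\Phi_a^{1-\zeta}$ is a contraction, so $\|W(\zeta)\|\le\|Y\|$. At the midpoint,
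\[
\|W(\tfrac12)\|^2=\E\big\langle Y,(\Pi C_a)(\Pi C_a)^\top\big\rangle=\|Y\|^2 .
\]
Hadamard's three-lines theorem now gives $\|Y\|^2\le8^{-2^i}\|\Phi_a\|\,\|Y\|$.
\end{proof}

We can now finish the proof. Since $2\cdot\frac25+\sum_{i\ge1}2^{2^i}8^{-2^i}<1$, Claim~\ref{cl:contract} and induction on $s$ give
\[
\|\Phi_s\|\le2^{-s}\|\Phi_0\| .
\]
So the last sum in Claim~\ref{cl:identity} has norm at most $2^{1-T}\|\Phi_0\|$.

The first sum equals $B(b)B(b)^\top$, where $B(b)$ places the matrices $\sqrt{\Pr[\xi]}\,B_a(b,\xi)$ side by side, for all $a<T$ and all $\xi$. We have
\[
\sum_{a<T}\|C_a\|^2=\sum_{a<T}\E\tr\Phi_a\le M:=2\sqrt R\,\|\Phi_0\| .
\]
Hence $\|B\|^2\le M$, and Claim~\ref{cl:count} gives $\|B^{=j}\|^2\le Mw^{-j}$ for $j>d$. By Lemma~\ref{lem:truncate}, the first sum is within $6\sqrt R\,2^{-d}\|\Phi_0\|$ of $\SoS_d$. As $d\ge T$, the proposition follows.
\end{proof}

\subsection{Decomposing after a Random Restriction}

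The next lemma holds for every block length $k\ge1$. Its proof rests on a one-coordinate inequality, which we state first.

\begin{lemma}\label{lem:onestep}
Let $r\ge2$, $q=r/(r-1)$, $v\ge1$ and $0\le\rho\le1/(rv^2)$. For a random PSD matrix $\sigma$, put $\bar\sigma=\E\sigma$ and $V=\bar\sigma-(\E\sigma^{1/2})^2$. Then
\[
(1-\rho)\tr\bar\sigma^q+\rho\tr\big(\bar\sigma+(v-1)V\big)^q\le\E\tr\sigma^q .
\]
\end{lemma}
\begin{proof}
We have $0\preceq V\preceq\bar\sigma$. The function $s\mapsto\tr(\bar\sigma+sV)^q$ is convex, and $y\mapsto y^{q-1}$ is operator monotone because $1<q\le2$. Hence
\begin{equation}\label{eq:convex}
\tr(\bar\sigma+(v-1)V)^q-\tr\bar\sigma^q\le q(v-1)\tr\big((v\bar\sigma)^{q-1}V\big)\le qv^2\tr(\bar\sigma^{q-1}V).
\end{equation}

For $z>0$, the inequalities $z^{q-1}\ge1+(q-1)\ln z$ and $\ln\sqrt z\ge1-1/\sqrt z$ give
\[
z^q-1-q(z-1)\ge(q-1)(z\ln z-z+1)\ge(q-1)(\sqrt z-1)^2 .
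\]
By homogeneity and continuity, for all $y,z\ge0$,
\[
(q-1)\,y^{q-1}(\sqrt z-\sqrt y)^2\le z^q-y^q-qy^{q-1}(z-y).
\]
Apply this to each eigenvalue $y$ of $\bar\sigma$ and each eigenvalue $z$ of $\sigma$. Sum the results, weighting each pair by the squared inner product of the two eigenvectors. This gives
\[
(q-1)\tr\big(\bar\sigma^{q-1}(\sigma^{1/2}-\bar\sigma^{1/2})^2\big)\le\tr\sigma^q-\tr\bar\sigma^q-q\tr\big(\bar\sigma^{q-1}(\sigma-\bar\sigma)\big).
\]
The last term has mean zero. Also $\E(\sigma^{1/2}-\bar\sigma^{1/2})^2=V+(\E\sigma^{1/2}-\bar\sigma^{1/2})^2\succeq V$. Therefore
\[
(q-1)\tr(\bar\sigma^{q-1}V)\le\E\tr\sigma^q-\tr\bar\sigma^q .
\]
Combine this with \eqref{eq:convex}, and use $\rho qv^2/(q-1)=\rho rv^2\le1$.
\end{proof}

\begin{lemma}\label{lem:restrict}
Let $r\ge2$, $v\ge1$ and $0\le\rho\le1/(rv^2)$. Let $\Phi$ be a PSD function of $b\in(\{\pm1\}^k)^G$. Let $A\subseteq G$ contain each element independently with probability $\rho$. Then there are functions $B_A$ of $b_A$ and numbers $\Theta_A\ge0$ such that $\E_A\Theta_A\le\sqrt R\,\|\Phi\|$ and, for all $A$ and $j$,
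\[
\E[\Phi\mid b_A]=B_AB_A^\top,\qquad
\|B_A^{=j}\|^2\le\Theta_A\,v^{-j}\Big(\binom{|A|}j2^{kj}\Big)^{1/r}.
\]
\end{lemma}
\begin{proof}
Put $q=r/(r-1)$. Index the characters of $b_A$ as $\chi_u$, and let $|u|$ be the degree of $\chi_u$. We construct PSD matrices $\Gamma_A$, made of $R\times R$ blocks $\Gamma_A[u,u']$, such that
\begin{equation}\label{eq:gram}
\E[\Phi\mid b_A]=\sum_{u,u'}v^{-(|u|+|u'|)/2}\chi_u\chi_{u'}\,\Gamma_A[u,u'],
\qquad\E_A\tr\Gamma_A^q\le\E\tr\Phi^q .
\end{equation}
The construction is by induction on $|G|$, for all $R$ at once. If $G$ is empty, take $\Gamma_\emptyset=\Phi$.

Otherwise pick $S\in G$, and fix the value $b'$ of the other blocks. Put $\sigma(b_S)=\Phi(b_S,b')$, and expand $\sigma^{1/2}=\sum_u\chi_u(b_S)C_u$. Let $\mathbf C$ be the block column with entries $v^{|u|/2}C_u$. Define two PSD functions of $b'$ by
\[
\Phi^0(b')=\bar\sigma,\qquad\Phi^1(b')=\mathbf C\mathbf C^\top .
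\]
The $C_u$ are symmetric, so Parseval's identity gives $\mathbf C^\top\mathbf C=\bar\sigma+(v-1)V$ in the notation of Lemma~\ref{lem:onestep}. This matrix has the same nonzero eigenvalues as $\Phi^1(b')$. Hence
\[
(1-\rho)\E\tr(\Phi^0)^q+\rho\E\tr(\Phi^1)^q\le\E\tr\Phi^q .
\]
Furthermore,
\[
\Phi(b_S,b')=\sum_{u,u'}v^{-(|u|+|u'|)/2}\chi_u(b_S)\chi_{u'}(b_S)\,\Phi^1(b')[u,u'] .
\]
This identity is linear in $\Phi^1$, so it survives averaging over any of the blocks of $b'$. For $S\notin A$, let $\Gamma_A$ be the matrix that the induction hypothesis assigns to $\Phi^0$ and $A$. For $S\in A$, use the one assigned to $\Phi^1$ and $A\setminus\{S\}$. Then \eqref{eq:gram} holds.

Let $\mathbf B_u$ be the block rows of $\Gamma_A^{1/2}$, and put $B_A=\sum_uv^{-|u|/2}\chi_u\mathbf B_u$. Then $\E[\Phi\mid b_A]=B_AB_A^\top$. The quantity $v^j\|B_A^{=j}\|^2$ is the trace of a principal submatrix of $\Gamma_A$ of dimension at most $R\binom{|A|}j2^{kj}$. By H\"older's inequality, the stated bound holds with $\Theta_A=R^{1/r}(\tr\Gamma_A^q)^{1/q}$. Finally,
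\[
\E_A\Theta_A\le R^{1/r}(\E\tr\Phi^q)^{1/q}\le R^{1/r+1/q-1/2}\|\Phi\|=\sqrt R\,\|\Phi\| .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:noise}
Let $d\ge1$ and $r\ge2$ satisfy $2^ke|G|/d\le2^r$, and let $\rho=1/(4w^2r)$. Then every PSD function $\Phi$ of $b$ satisfies
\[
\dist(\Noise_\rho\Phi,\SoS_d)\le3\sqrt R\,2^{-d}\|\Phi\| .
\]
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:restrict} with $v=2w$. For $j>d$ we have $\binom{|A|}j2^{kj}\le2^{rj}$, and so $\|B_A^{=j}\|^2\le\Theta_Aw^{-j}$. Let $B$ place the matrices $\sqrt{\Pr[A]}\,B_A$ side by side. Then $BB^\top=\E_A\E[\Phi\mid b_A]=\Noise_\rho\Phi$ and $\|B\|^2=\E\tr\Phi$. Thus Lemma~\ref{lem:truncate} applies with $M=\sqrt R\,\|\Phi\|$.
\end{proof}

\section{Proof of SDP Lower Bounds}\label{sec:proofs}

\subsection{Random Instances}

\paragraph{Setting parameters.}
For Theorem~\ref{thm:main}, let $T=2^h$ be the largest power of two with $18h^2T\le c_1\ell$, and put $d=18h^2T$. Then $T=\Omega(\ell/\log^2\ell)$, which tends to infinity.

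\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta$ be the density of the given distribution, and suppose that $R\le2^{T/3}$. Draw $I'=(G',b')$ from $\D(Lp)$, and let $I\sim\D(p)$ be its $L$-thinning. Put $\Phi(I)=F(I)_-$ and $\Psi(I')=\E[\Phi(I)\mid I']$. By the second part of Lemma~\ref{lem:algebra},
\[
\|\Phi(I)\|^2=-\E\langle F(I),\Phi(I)\rangle=-\E\langle F(I'),\Psi(I')\rangle .
\]
Condition on $G'$. The first part of Lemma~\ref{lem:algebra} and Proposition~\ref{prop:thin} give
\[
-\E\big[\langle F(I'),\Psi(I')\rangle\,\big|\,G'\big]\le8\sqrt R\,2^{-T}\,\E\big[|F(I')|^2\,\big|\,G'\big]^{1/2}\,\E\big[|\Phi(I)|^2\,\big|\,G'\big]^{1/2}.
\]
Average over $G'$, and use Cauchy--Schwarz and \eqref{eq:normF}. We obtain
\[
\|\Phi(I)\|\le16R^{3/2}2^{-T}\le16\cdot2^{-T/2}.
\]
So Proposition~\ref{prop:value} applies with $\delta=4\cdot2^{-T/4}$. It gives $\SDP(I)\ge(\beta-o(1))m$ with high probability. When $\beta=1$, it gives $\SDP(I)\ge(1-12\cdot2^{-T/4})m$. Both assertions follow for a small enough $c$.
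\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\eta$ be $(t-1)$-wise uniform and supported on satisfying assignments. Put
\[
d=\lfloor c_1\ell\rfloor,\qquad r=\big\lceil\log_2(2^{k+1}e\Delta n/d)\big\rceil,\qquad\rho=\frac1{4w^2r}.
\]
Since $\Delta n/\ell=\Delta^{t/(t-2)}\le\Delta^3$, we have $\rho=\Omega(1/\log(2\Delta))$. Suppose that $R\le2^{d/3}$.

The density $\eta'=1+\rho(\eta-1)$ is also $(t-1)$-wise uniform, and
\[
\E[\eta'P]=\E P+\rho(1-\E P)\ge\E P+2^{-k}\rho .
\]
Let $F$ and $F'$ be the matrix functions defined by $\eta$ and $\eta'$. By Lemma~\ref{lem:algebra}, $F'=\Noise_\rho F$. Put $\Phi=F'_-\,\Ind(m\le2\Delta n)$. For each $G$ the operator $\Noise_\rho$ is self-adjoint, so
\[
\|\Phi\|^2=-\E\langle F',\Phi\rangle=-\E\langle F,\Noise_\rho\Phi\rangle .
\]
Only sets $G$ with $|G|\le2\Delta n$ contribute, and Corollary~\ref{cor:noise} applies to them. Conditioning on $G$ as in the previous proof gives
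\[
\|\Phi\|\le6R^{3/2}2^{-d}\le6\cdot2^{-d/2}.
\]
Apply Proposition~\ref{prop:value} to $\eta'$ with $\delta=3\cdot2^{-d/4}$. Because $\ell\ge\log n$, all its error terms are $n^{-\Omega(1)}=o(\rho)$. So with high probability $\SDP(I)\ge(\E P+2^{-k-1}\rho)m$.
\end{proof}

\subsection{Worst-Case Instances}

Here we use the following SoS lower bound. In this subsection, degree has its usual meaning for functions on $\{\pm1\}^N$.

\begin{fact}[{\cite[Corollary~1.3]{BCK15}}; see also \cite{KMOW17}]\label{fact:sos}
Let $P$ support a pairwise uniform distribution on its satisfying assignments, and let $\eps>0$. There is $\gamma\in(0,\frac12)$ such that the following holds for all large $N$, with $d=\lfloor\gamma N\rfloor$. There are an instance $I$ on $N$ variables with optimum at most $(\E P+\eps)m$, and a linear functional $\tilde{\mathbb E}$ on functions of degree at most $2d$, such that $\tilde{\mathbb E}1=1$, $\tilde{\mathbb E}f_I=m$, and $\tilde{\mathbb E}g^2\ge0$ whenever $\deg g\le d$.
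\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:worst}]
Put $v=2^{12/\gamma}$ and $\rho=1/(2v^2)$, and suppose that $R\le2^{\rho n/2}$. Apply Lemma~\ref{lem:restrict} to the function $Q(x)$, with blocks of one bit and $r=2$. We have $\|Q\|\le R$. By Markov's inequality and the concentration of $|A|$, some set $A$ has $N:=|A|\ge\rho n/2$ and $\Theta_A\le2R^{3/2}$. Note that $R\le2^N$.

Write $B_A=B_{\rm lo}+B_{\rm hi}$, where $B_{\rm lo}$ is the part of degree at most $d=\lfloor\gamma N\rfloor$. Then $\|B_A\|^2=\E\tr Q\le2^N$. Since $\binom Nj2^j\le4^N$,
\[
\|B_{\rm hi}\|^2\le2R^{3/2}2^N\sum_{j>d}v^{-j}\le4\cdot2^{-9N}.
\]
It follows that
\[
\E\big|B_AB_A^\top-B_{\rm lo}B_{\rm lo}^\top\big|\le2\|B_A\|\,\|B_{\rm hi}\|\le4\cdot2^{-4N}.
\]

Place the instance of Fact~\ref{fact:sos} on the variables in $A$, and put
\[
H(x)=\sum_{\alpha\subseteq A,\ |\alpha|\le2d}\tilde{\mathbb E}[\chi_\alpha]\,\chi_\alpha(x).
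\]
Each such $\chi_\alpha$ is a product $\chi\chi'$ of two characters of degree at most $d$. The inequalities $\tilde{\mathbb E}(\chi\pm\chi')^2\ge0$ give $|\tilde{\mathbb E}\chi_\alpha|\le1$, and hence $|H|\le2^N$. Also $\E H=1$, $\E[Hf_I]=m$ and $\E[HB_{\rm lo}B_{\rm lo}^\top]\succeq0$. Since $H$ depends only on $x_A$,
\[
\E_x[H(x)Q(x)]=\E[HB_AB_A^\top]\succeq-4\cdot2^{-3N}\,\Id .
\]
Lemma~\ref{lem:feasible} with $\beta=1$ gives $\SDP(I)\ge(1-8\cdot2^{-3N})m$. The theorem holds with $c=\rho/2$.
\end{proof}

\end{document}
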